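\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}

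\begin{document}

\title[Hyperbolic sine-Gordon model beyond variance blowup]{Hyperbolic sine-Gordon model beyond variance blowup:\\ friction and noise from Hamiltonian dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the frequency-truncated hyperbolic sine-Gordon model on the two-dimensional torus, at Gibbs equilibrium, for any $\beta^2>6\pi$. The coupling is scaled so that the nonlinearity has finite space-time variance. We prove that, as the cutoff is removed, the nonlinearity turns into a linear friction term and a space-time white noise, with an explicit Green--Kubo coefficient. For the deterministic Hamiltonian equation this holds on a time interval independent of the cutoff. In the presence of a polynomially small noise it holds for all times. In particular, the stochastic damped sine-Gordon equation is, for a short time, a limit in law of deterministic wave equations. The proof transports the Gibbs measure to a Gaussian measure and propagates a class of Wiener chaos expansions whose wave packets never meet in the future.
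\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hyperbolic sine-Gordon model}
The stochastic damped sine-Gordon equation on $\T^2=(\R/2\pi\Z)^2$ is
\begin{equation}\label{SG}
\partial_t^2u+\partial_tu+(1-\Delta)u+\gamma\sin(\beta u)=\sqrt2\,\xi ,
\end{equation}
where $\xi$ is space-time white noise. The friction and the noise represent an external heat bath. To give \eqref{SG} a meaning, one truncates the nonlinearity at frequency $N$ and takes $\gamma=\gamma_N(\beta)\sim N^{\beta^2/4\pi}$. The limiting Gibbs dynamics was constructed by Oh, Robert, Sosoe and Wang \cite{ORSW} for $\beta^2<2\pi$, and by Zine \cite{Z} for $\beta^2<\beta_*^2\approx2.046\pi$.

Zine also found that the space-time variance of the renormalized nonlinearity diverges when $\beta^2\ge6\pi$, although the parabolic model is well-posed up to $8\pi$ \cite{CHS}. This raises the question of what the hyperbolic model does above $6\pi$. We answer it at the coupling for which the variance stays finite. The field then acts as its own heat bath.

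\subsection{Setup and main result}
Fix a smooth, radial, non-increasing $\chi:\R^2\to[0,1]$, equal to $1$ on $\{|k|\le\frac12\}$ and supported in $\{|k|\le1\}$, and set $\Pi_N=\chi(D/N)$. Let $\mu_1$ be the Gaussian measure with covariance $(1-\Delta)^{-1}$, and let $\mu_0$ be spatial white noise. Given $\lambda,\beta'\ne0$, $g\in\R$, $M\ge1$ and $\nu_N\ge0$, consider
\begin{equation}\label{micro}
\begin{split}
\partial_t^2u_N+\nu_N\partial_tu_N+(1-\Delta)u_N&+\lambda N^{3/2}\,\Pi_N\sin(\beta\Pi_Nu_N)\\
&+g\,\Pi_M\sin(\beta'\Pi_Mu_N)=\sqrt{2\nu_N}\,\xi .
\end{split}
\end{equation}
The data $(u_N,\partial_tu_N)(0)$ are independent of $\xi$. Their law is the invariant Gibbs measure, which is proportional to
\[
\exp\Big(\frac{\lambda N^{3/2}}\beta\int_{\T^2}\cos(\beta\Pi_Nu)+\frac g{\beta'}\int_{\T^2}\cos(\beta'\Pi_Mu)\Big)\,d\mu_1\otimes d\mu_0 .
\]
The main case is $g=\nu_N=0$, which is the deterministic truncated sine-Gordon equation. The term with $g$ is included so that the limit can be nonlinear. Define
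\begin{equation}\label{eta}
\eta=\frac12\int_0^\infty\!\!\int_{\R^2}\exp\Big(-\frac{\beta^2}{4\pi^2}\int_{\R^2}\chi(k)^2\,\frac{1-\cos(t|k|)\cos(k\cdot x)}{|k|^2}\,dk\Big)\,dx\,dt .
\end{equation}
The integrand is $O(\jb{(t,x)}^{-\beta^2/2\pi})$, so $0<\eta<\infty$ when $\beta^2>6\pi$.

\begin{theorem}\label{main}
Let $\beta^2>6\pi$. There are $c_0,c_1>0$, depending only on $\beta$ and $\chi$, with the following property. Let $\nu_N\to\nu\in[0,\infty)$ and $T>0$, and assume one of the following:
\begin{itemize}
\item[(i)] $T\le c_0\lambda^{-2}$ (here $\nu_N\equiv0$ is allowed);
\item[(ii)] $\nu_N\ge N^{-c_1}$ for large $N$ (here $T$ is arbitrary).
\end{itemize}
Let $u$ be the solution, started from its Gibbs measure, of
\begin{equation}\label{macro}
\partial_t^2u+(\nu+\lambda^2\eta)\,\partial_tu+(1-\Delta)u+g\,\Pi_M\sin(\beta'\Pi_Mu)=\sqrt{2(\nu+\lambda^2\eta)}\;\xi .
\end{equation}
Then $u_N\to u$ in law in $C([0,T];H^{-2}(\T^2))$. Moreover, any finite family of Fourier coefficients of $(u_N,\partial_tu_N)$, taken at finitely many times in $[0,T]$, converges jointly in law to the same family for $(u,\partial_tu)$.
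\end{theorem}

Equation \eqref{SG} can therefore be derived from Hamiltonian mechanics. Write $\gamma_M(\beta')=\exp\big(\frac{\beta'^2}2\E_{\mu_1}|\Pi_Mu(x)|^2\big)$.

\begin{corollary}\label{cor}
Let $\beta^2>6\pi$, $0<\beta'^2<\beta_*^2$, $\lambda=\eta^{-1/2}$ and $\nu_N\equiv0$. There is a sequence $M_N\to\infty$ such that the solutions of the deterministic equation \eqref{micro}, with $M=M_N$ and $g=\gamma_{M_N}(\beta')$, converge in law in $C([0,c_0\eta];H^{-2}(\T^2))$ to the renormalized Gibbs dynamics of \eqref{SG} with parameter $\beta'$.
\end{corollary}

\subsection{Prior works}
\subsubsection{Variance blowup}
Hairer \cite{H} showed, for the KPZ equation, that a diverging variance can be compensated by a vanishing multiplicative constant, and that a new white noise then appears in the limit. The coupling $N^{3/2}$ follows his prescription. Dispersive analogues were proved by Li, Li, Oh and Tzvetkov \cite{LLOT} for BBM, and by Li, Li, Liu, Oh and Tzvetkov \cite{LLLOT} for the quadratic wave equation. In these two works the linear solution tends to zero, and a central limit theorem for the second Picard iterate produces a forcing term. In our setting the linear solution does not vanish, and the field reacts on the noise that it creates. This reaction produces the friction.

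\subsubsection{Stochastic equations from Hamiltonian dynamics}
For a system coupled to a separate linear reservoir, such limits go back to Ford, Kac and Mazur \cite{FKM} and to Davies \cite{D}. For closed nonlinear systems, the model result is Lanford's short-time theorem for hard spheres \cite{L}; equilibrium fluctuations are treated in \cite{BGSS}. For waves, the closest result we know is that of Lukkarinen and Spohn \cite{LS}. They obtain the damping of the equilibrium two-point function of a weakly nonlinear lattice Schr\"odinger equation, in dimension $d\ge4$ and for a short kinetic time. Deng and Hani \cite{DH} derived the nonlinear wave kinetic equation. Both works rest on Feynman diagram expansions for a cubic nonlinearity. Theorem~\ref{main} identifies the full limiting process, for a non-polynomial equation in dimension two, by a different method.

\subsection{Main challenges and ideas}
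At the scale of the cutoff, \eqref{micro} has coupling $N^{-1/2}$ and must be followed for a time of order $N$. This is the kinetic time scale. We work with observables, as in the Fock space analysis of generators of singular SPDEs (see for example \cite{CGT}).

\subsubsection{Gaussian coordinates}
We straighten the Gibbs measure with an approximate version of the Kim--Milman heat flow map \cite{KM}, which Shenfeld \cite{S} applied to the sine-Gordon measure. The flow is estimated through four terms of the Brydges--Kennedy expansion \cite{BK,BB}. In the new coordinates the interaction is essentially $\cC-\cC^*$, where $\cC$ creates many high-frequency particles near one point. Since these particles disperse, $\cC$ satisfies a smoothing estimate in the sense of Kato \cite{K}. This lets us take time steps whose macroscopic length is a small negative power of $N$.

\subsubsection{States without future collisions}
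The limit is Markovian only if a created cluster never reassembles. We encode this in a closed subspace, spanned by configurations of wave packets no two of which meet in the future. On this subspace $\cC^*$ acts only on the cluster that has just been created, and the result is a one-body operator. One time step almost preserves the subspace. Hence the errors add up over the steps instead of growing exponentially.

\subsubsection{Growth of the chaos order}
The argument needs the number of particles to stay below a small power of $N$. A cancellation between opposite charges shows that its moments grow at most like $N^{C\lambda^2t}$. This gives (i). A polynomially small noise stops the growth, which gives (ii).

\subsection{Final remarks}
\begin{remark}
We do not know whether the deterministic limit holds for all times. We also do not treat $\beta^2\le6\pi$, which includes the range of the well-posedness conjecture in \cite{Z}.
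\end{remark}

\begin{remark}
The Wick coupling $\gamma_N(\beta)$ corresponds to $\lambda\sim N^{\beta^2/4\pi-3/2}$, hence formally to a friction of order $N^{\beta^2/2\pi-3}$. This suggests that between $6\pi$ and $8\pi$ the Wick-renormalized model is overdamped and becomes parabolic on a longer time scale. This is only a heuristic.
\end{remark}

Section~\ref{S2} sets up the operator calculus, and Section~\ref{S3} introduces the Gaussian coordinates. Section~\ref{S4} analyzes one time step. Section~\ref{S5} identifies the friction and proves the main results.

\section{Preliminaries}\label{S2}

\subsection{Notations}
Implicit constants may depend on all fixed parameters, but not on $N$. Exponents written $C$ are absolute. The symbol $N^{o(1)}$ means $O(N^\varepsilon)$ for every $\varepsilon>0$, and errors $O(N^{-\infty})$ are usually omitted.

Fix $\theta\in(0,10^{-3}]$ with $\beta^2/4\pi\ge\frac32+250\theta$. Choose a large absolute integer $A_0$, and then $A_1$ large in terms of $A_0$ and $\theta$. Set
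\[
\delta=A_1^{-5},\quad m=N^\delta,\quad\tau=m^{-A_0},\quad K=12A_0,\quad\ell_0=m^{A_1},\quad\ell_{i+1}=\ell_i^{A_1}\quad(i=0,1,2).
\]
A quantity is \emph{negligible} if it is $O(m^{CK}\ell_0^{-\theta})$. Such a quantity is $O(\tau^2)$. Both $\ell_i^C\ell_{i+1}^{-1/3}$ and $\ell_3^CN^{-\theta/10}$ are negligible.

We rescale to $\phi(t,x)=u_N(t/N,x/N)$ on $\Lambda=(\R/2\pi N\Z)^2$. The modes $|k|>1$ decouple, and we discard them. Let $H\subset L^2(\Lambda)$ be the space of real functions with frequencies $|k|\le1$. Put $\omega=(N^{-2}-\Delta)^{1/2}$ and $p=\partial_t\phi$. The generator of the dynamics is
\[
p\cdot\nabla_\phi-(\omega^2\phi+\nabla V_0+\nabla U)\cdot\nabla_p-\frac{\nu_N}N\cN_p,\qquad\cN_p=p\cdot\nabla_p-\Delta_p,
\]
where
\[
V_0=-\frac\lambda{\beta\sqrt N}\int_\Lambda\cos(\beta\chi(D)\phi),\qquad U=-\frac g{\beta'N^2}\int_\Lambda\cos\big(\beta'\chi(ND/M)\phi\big).
\]
The invariant measure is proportional to $e^{-V_0-U}\mu$. Under $\mu$, the vector $X=(q,p)=(\omega\phi,p)$ is a standard Gaussian in $\fh=H\oplus H$. Adjoints are taken in $L^2(\mu)$.

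Fix $M'\ge M$, and let $\fl\subset\fh$ consist of the modes $|k|\le M'/N$. The orthonormal coordinates on $\fl$ are the Fourier coefficients of $(\jb\nabla u_N,\partial_tu_N)$. In these coordinates $U$ does not depend on $N$.

\subsection{Profiles}
For $f\in\fh$ write $f(x)=|\Lambda|^{-1}\sum_k\hat f(k)e^{ik\cdot x}$. We denote by $\|f\|$ its $L^2$ norm, and we put $|f|=\sup|\hat f|$. Let $\Omega(f_1,f_2)=(-\omega f_2,\omega f_1)$ and $O_t=e^{-t\Omega}$. The \emph{translate} of $f$ by $z=(t,x)$ is $f_z=O_tf(\cdot-x)$.

We call $f$ \emph{admissible} if $\hat f$ is the restriction of a smooth function supported in the unit ball with $|\partial^j\hat f|\les_j\omega^{-1-|j|}$. Then $\|f\|^2\les\log N$. A \emph{shell of scale} $\ell\in[\frac12,N]$ is an admissible $h$ with frequencies in $\frac1{2\ell}\le|k|\le\frac1\ell$. It satisfies $\|h\|\les1$ and $|h|\les\ell$.

Let $G_s$ be the kernel of $\chi(D)e^{-s\omega^2}$. For $0\le s\le N^2$, the profiles
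\[
\zeta^s=(\beta\omega^{-1}G_s,0),\qquad e^s_p=\jb s^{1/2}(0,G_s),\qquad e^s_q=\jb s(\omega G_s,0)
\]
are admissible. For $e\in\{e^s_p,e^s_q\}$ and admissible $f$, direct summation gives
\begin{equation}\label{prof}
|e|\les\jb s^{1/2},\quad|\jb{e_z,f}|\les1,\quad\|\chi(\ell D)\zeta^s\|^2=\frac{\beta^2}{2\pi}\log\frac N{\max(\ell,\jb s^{1/2})}+O(1).
\end{equation}

\begin{lemma}\label{disp}
Let $h$ be a shell of scale $\ell$, let $f$ be admissible, and put $c(z)=\jb{h_z,f}$. On $[-2N,2N]\times\Lambda$ we have
\[
|c(z)|\les\jb{z/\ell}^{-1/2},\qquad\int|c|^5\les\ell^3,\qquad\int|c|^3\les\ell^3N^{1/2}.
\]
\end{lemma}

\begin{proof}
After rescaling the frequency by $\ell$, the factors $e^{\pm it(\omega-|k|)}$ have bounded derivatives on the support of $\hat h$. By Poisson summation, $c$ is then a sum of periodized half-wave kernels at scale $\ell$. Stationary phase bounds these kernels by $\jb{t/\ell}^{-1/2}\jb{(|t|-|x|)/\ell}^{-10}$, which gives the first estimate. The other two follow because $\|c(t,\cdot)\|_{L^2}\les\ell$ by Plancherel.
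\end{proof}

\subsection{Operators on Wiener chaos}
Put $X(f)=\jb{X,f}$ and $E(f)=e^{iX(f)}$. The \emph{annihilator} $D_f$ is the derivative in the direction $f$, and the \emph{creator} is $D_f^*=X(f)-D_f$. Let $\cN$ be the number operator, $\cF_n$ the subspace $\{\cN\le n\}$, and $\cM=\cN+\sqrt m$. Second quantization is denoted by $d\Gamma$, so that $D_a^*D_b=d\Gamma(a\otimes b)$. With $\Phi(\zeta)=i(D_\zeta^*-D_\zeta)$ we have
\begin{gather}
[D_a,D_b^*]=\jb{a,b},\qquad[D_a,E(\zeta)]=[E(\zeta),D_a^*]=i\jb{a,\zeta}E(\zeta),\label{ccr}\\
E(\zeta)^*\cN E(\zeta)=\cN+\Phi(\zeta)+\|\zeta\|^2,\qquad\int_\Lambda\|D_{f_z}F\|^2dx\le|f|^2\jb{F,\cN F}.\label{num}
\end{gather}
The scalar factors in \eqref{ccr} are called \emph{contractions}.

All our exponents satisfy $\|\zeta\|^2\les\log N$. By \eqref{num}, duality and interpolation, $\cM^rE(\zeta)\cM^{-r}$ is then bounded uniformly in $N$ for every real $r$. Also, for $n\ge m$ the $j$-fold commutator of $E(\zeta)$ with $\cN$ has norm $O((n\log N)^{j/2})$ on $\cF_n$. Hence $E(\zeta)$ maps $\cF_n$ into $\cF_{2n}$, up to $O(n^{-\infty})$ in every norm $\|\cN^j\cdot\|$. Between two projections onto $\cF_m$ we only compose boundedly many such operators. \emph{From now on, operator norms are taken on $\cF_n$ with $n=O(m)$.}

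The free generator is $\cA_0=d\Gamma(\Omega)$. For an operator $\cB$ we write $\cB(t)=e^{-t\cA_0}\cB e^{t\cA_0}$. A \emph{monomial} is an operator $\cO$ with
\[
\cO(t)=\int_\Lambda D^*_{a_{1,z}}\cdots D^*_{a_{j,z}}\,E(\zeta_z)\,D_{b_{1,z}}\cdots D_{b_{l,z}}\,dx,\qquad z=(t,x),
\]
where $j,l\ge1$ and $j+l\le50$. Its \emph{legs} $a_i,b_i$ and its \emph{exponent} $\zeta$ are sums of $O(1)$ translates of admissible profiles. By Cauchy--Schwarz and \eqref{num},
\begin{equation}\label{triv}
\|\cO(t)\|\les m^C|a_1||b_1|\prod_{i\ge2}\|a_i\|\prod_{i\ge2}\|b_i\|.
\end{equation}

\begin{lemma}\label{kato}
Let $I$ be an interval with $|I|\le N$, and let $h_i$ be translates of shells of scale at most $\ell$. For any Hilbert space valued function $Y$,
\begin{equation}\label{schur}
\Big\|\int_{I\times\Lambda}h_{1,z}\otimes\dots\otimes h_{5,z}\otimes Y_z\,dz\Big\|\les\ell^{3/2}\|Y\|_{L^2(I\times\Lambda)}.
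\end{equation}
If $h_1,\dots,h_5$ are among the creators of $\cO$, then
\begin{equation}\label{smooth}
\Big\|\int_I\cO(t)Y(t)\,dt\Big\|\les m^C\ell^{3/2}|b_1|\,\|Y\|_{L^2(I)} ,
\end{equation}
also with the norm $\|\cM^r\cdot\|$ on both sides. With three shells instead of five, both bounds hold with an extra factor $N^{1/4}$.
\end{lemma}

\begin{proof}
The square of the left side of \eqref{schur} is $\iint\prod_i\jb{h_{i,z},h_{i,z'}}\jb{Y_z,Y_{z'}}\,dz\,dz'$. Apply Schur's test, H\"older's inequality and Lemma~\ref{disp}. A creator acts by a tensor product, a symmetrization and a factor $\cN^{1/2}$. So \eqref{smooth} follows from \eqref{schur} and \eqref{num}. The weights are harmless because legs shift $\cN$ by one and $E(\zeta)$ is bounded in the weighted norms.
\end{proof}

The next identity extracts shells from an exponential.

\begin{lemma}\label{expand}
Put $\zeta_{[\ell]}=\chi(\ell D)\zeta$, $h_\ell=-\ell\partial_\ell\zeta_{[\ell]}$ and $c_\ell=e^{-(\|\zeta\|^2-\|\zeta_{[\ell]}\|^2)/2}$. For $\frac12\le\ell\le R\le N$,
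\[
c_\ell E(\zeta_{[\ell]})=c_RE(\zeta_{[R]})+i\int_\ell^Rc_{\ell'}\big(D^*_{h_{\ell'}}E(\zeta_{[\ell']})+E(\zeta_{[\ell']})D_{h_{\ell'}}\big)\frac{d\ell'}{\ell'} .
\]
\end{lemma}

\begin{proof}
Differentiate the left side in $\ell$ and use \eqref{ccr}.
\end{proof}

At $\ell=\frac12$ the left side is $E(\zeta)$. Iterating $n$ times gives the \emph{expansion of order $n$ up to scale $R$}. Its \emph{full} terms have $n$ new legs, and exponent $\zeta_{[\ell]}$ and weight $c_\ell$, where $\ell$ is the largest scale of these legs. Its \emph{terminal} terms have fewer new legs, exponent $\zeta_{[R]}$ and weight $c_R$. Each new leg is a sum of $O(1)$ translates of shells.

For a superposition $\cB$ of products of creators, annihilators and exponentials, set
\[
[\cB]=N^{1/2}\Big(\|\cB\|+\sup_{|I|\le\tau N}|I|^{-1/2}\Big\|\int_I\cB(t)\,dt\Big\|\Big).
\]
Note that $[\cB]\les\tau^{1/2}N\|\cB\|$. The following is a borderline form of Young's estimate for iterated integrals.

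\begin{lemma}\label{young}
For $|I|\le\tau N$,
\[
\Big\|\int_{t_1>\dots>t_n,\ t_i\in I}\cB_1(t_1)\cdots\cB_n(t_n)\Big\|\les_n(\log N)^n\Big(\frac{|I|}N\Big)^{n/2}\prod_i[\cB_i].
\]
\end{lemma}

\begin{proof}
This is clear if $n=1$ or $|I|\le1$. Otherwise bisect $I$ until the pieces have length at most $1$. Tuples lying in a single final piece contribute at most $|I|N^{-n/2}\prod[\cB_i]$. Any other tuple is first separated at some level $l$. There the integral over each of the $2^l$ intervals is a sum of products of two shorter iterated integrals. Use induction on $n$ and $2^l2^{-ln/2}\le1$, and sum over the $O(\log N)$ levels.
\end{proof}

\section{Gaussian coordinates}\label{S3}

\subsection{Transport of the Gibbs measure}
Let $\cG=-\nabla_\phi^*\nabla_\phi=\Delta_\phi-\omega^2\phi\cdot\nabla_\phi$. Define $V_s=\sum_{n=1}^4V_s^n$ by
\[
V^1_s=e^{s\cG}V_0,\qquad V^n_s=-\sum_{i+j=n}\int_0^se^{(s-r)\cG}(\nabla V^i_r\cdot\nabla V_r^j)\,dr .
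\]
Then $V_s$ is even in $\phi$, and it solves Polchinski's equation up to an error:
\begin{equation}\label{polch}
\partial_sV_s-\cG V_s+|\nabla V_s|^2=\mathcal E_s:=\sum_{i+j\ge5}\nabla V^i_s\cdot\nabla V^j_s .
\end{equation}
For a configuration of charges $\varrho=\sum_{i\le n}\pm\delta_{x_i}$, Mehler's formula gives
\begin{equation}\label{damp}
e^{(s-r)\cG}e^{i\beta\jb{G_r*\varrho,\phi}}=e^{-\beta^2\int_r^s\|G_{r'}*\varrho\|^2dr'}\,e^{i\beta\jb{G_s*\varrho,\phi}} .
\end{equation}
Hence $V^n_s=\int w^n_s(\varrho)e^{i\beta\jb{G_s*\varrho,\phi}}d\varrho$, with real weights that are invariant under translations and under $\varrho\mapsto-\varrho$. For $n\ge2$, the weight arises by joining two configurations $\varrho',\varrho''$ at a time $r$, with the factor $\beta^2\jb{G_r*\varrho',G_r*\varrho''}$, and then applying the damping factor in \eqref{damp}. Since $G_r$ decays rapidly, we may assume that the joined configuration has diameter at most $N^{o(1)}\jb r^{1/2}$.

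Put $\mathsf q_s(\varrho)=\|G_{s/2}*\varrho\|_{L^1}$ and $W^n_j(s)=|\Lambda|^{-1}\int|w^n_s|\,\mathsf q_s^j\,d\varrho$. By translation invariance, $\|\nabla V^n_s\|_{L^\infty}\les W_1^n(s)$ and $\|\nabla^2V_s^n\|_{H\to H}\les W^n_2(s)$, uniformly in $\phi$.

\begin{lemma}\label{mayer}
For $s\le N^2$ and $n\le4$,
\[
W_1^n(s)+\jb s^\theta W_2^n(s)\le N^{o(1)}\jb s^{-1}\big(\jb s/N^2\big)^{n/4}.
\]
\end{lemma}

\begin{proof}
We prove this by induction, with $\theta_n=5^{4-n}\theta$ in place of $\theta$. We suppress the factors $N^{o(1)}$ and $N^{-n/2}$. For $n=1$ the damping factor is $\alpha_s=e^{-(\|\zeta^0\|^2-\|\zeta^s\|^2)/2}\les\jb s^{-3/4-125\theta}$, by \eqref{prof}.

Let $n\ge2$. The function $\mathsf q_s$ is bounded, subadditive and non-increasing in $s$. The joining factor, integrated in absolute value over relative translations, is $O(\mathsf q_r(\varrho')\mathsf q_r(\varrho''))$. Let $\varrho=\varrho'+\varrho''$, and let $d\ge1$ bound its diameter.

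If $\varrho$ is neutral, then $\mathsf q_s(\varrho)\les(\jb r/\jb s)^{1/2}$. Otherwise $\|G_{r'}*\varrho\|^2\ge\|G_{r'}\|^2-O(d\,r'^{-3/2})$ for $r'\ge d^2$, so the damping factor is $\les(\jb r/\jb s)^{3/4}$. In both cases
\[
W_1^n(s)\les\int_0^s(\jb r/\jb s)^{1/2}\jb r^{n/4-2}dr\les\jb s^{n/4-1}.
\]
For $W_2^n$, the same argument bounds the contribution of the time $r$ by $(\jb r/\jb s)^{3/4}\jb r^{n/4-2}$. The inequality $\mathsf q_s(\varrho)^2\les\mathsf q_r(\varrho')+\mathsf q_r(\varrho'')$ bounds it also by $\jb r^{n/4-2-\theta_{n-1}}$. The geometric mean with weights $\frac45,\frac15$ is $(\jb r/\jb s)^{3/5}\jb r^{n/4-2-\theta_n}$. Its integral over $[0,s]$ is $\les\jb s^{n/4-1-\theta_n}$.
\end{proof}

Let $S_s$ be the flow of the vector field $\nabla V_s$. Set $s_*=N^{2-\theta}$, $S=S_{s_*}$ and $J=(\nabla S)\circ S^{-1}$. By Lemma~\ref{mayer}, $\int_0^{s_*}\|\nabla^2V_s\|\,ds\le N^{-2\theta+o(1)}$. Since $S(0)=0$,
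\begin{equation}\label{near}
\|J-1\|\les N^{-\theta},\qquad\|S^{-1}\phi-\phi\|\les N^{-\theta}\|\phi\|.
\end{equation}

\begin{lemma}\label{transport}
The image of the Gibbs measure under $(\phi,p)\mapsto(S\phi,p)$ is $\tilde\rho\propto e^{-U-Z}\mu$, where $Z(0)=0$ and $\|\nabla Z(\phi)\|\les N^{-1-\theta/2}(1+\|\phi\|/N)$. In particular $e^{-Z}\to1$ in $L^2(\mu)$.
\end{lemma}

\begin{proof}
By the continuity equation and \eqref{polch}, up to a constant,
\[
Z=V_{s_*}-\int_0^{s_*}\mathcal E_s\circ S_s\circ S^{-1}\,ds+(U\circ S^{-1}-U).
\]
The first term is even, with Hessian $O(N^{-2-\theta/2})$. For the second, Lemma~\ref{mayer} gives $\|\nabla\mathcal E_s\|\le N^{1+o(1)}\jb s^{-2-\theta}(\jb s/N^2)^{5/4}$, whose integral is at most $N^{-1-2\theta+o(1)}$. For the third, use \eqref{near} and $\|\nabla^jU\|\les N^{-j}$.

It follows that $|Z|\les N^{-\theta/2}(1+\|\phi\|^2/N^2)$. In orthonormal coordinates $\|\phi\|^2/N^2=\sum_{|n|\le N}\jb n^{-2}q_n^2$. This quadratic form has norm $1$ and trace $O(\log N)$, which gives the last claim.
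\end{proof}

\subsection{The generator}
From now on $\phi$ and $q$ denote the new coordinates. Let $\mathbf P_t$ be the Markov semigroup in these coordinates, and let $\mathbf U_t=e^{-U/2}\mathbf P_te^{U/2}$. By invariance of $\tilde\rho$, $\mathbf U_t$ is a contraction for the norm
\[
\|F\|_*=\|e^{U/2}F\|_{L^1(\tilde\rho)}\les\|F\|,
\]
where $\|F\|$ is the norm of $L^2(\mu)$. The Hamiltonian part of the generator of $\mathbf P_t$ is $\nabla_p^*J^T\nabla_\phi-(\nabla_\phi^*+\nabla U+\nabla Z)J\nabla_p$. For a matrix-valued function $B(\phi)$, put $\cL\{B\}=\nabla_p^*B^T\omega\nabla_q-\nabla_q^*\omega B\nabla_p$. By \eqref{near} and Lemma~\ref{transport}, the generator of $\mathbf U_t$ is
\begin{equation}\label{gen}
\cL=\cA_0+\cL_U-\frac{\nu_N}N\cN_p+\cL\{J-1\}+O(m^CN^{-1-\theta/2}),
\end{equation}
where $\cL_U=\frac12(\nabla_p^*\nabla U-\nabla U\cdot\nabla_p)$. The operator $\cL_U$ is skew, acts only on $\fl$, and has norm $O(m^C/N)$.

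A superposition $\int\cO\,d\varpi$ of monomials is called \emph{local} if the following hold.
\begin{itemize}
\item The measure $\varpi$ has total variation $O(\ell_0^C/N)$. It is invariant under reversing the signs of all legs and of the exponent.
\item Each leg is a translate by $O(\ell_1)$ of an admissible $f$ with $|f|\les\ell_0$.
\item Each exponent is a sum of $O(1)$ translates by $O(\ell_1)$ of profiles $\pm\chi(\ell D)\zeta^s$ with $\ell,\sqrt s\les\ell_0$. The sum of these signs is its \emph{charge}.
\end{itemize}
Here we identify monomials that differ by the signs of two legs. Finally, put $J_1=\int_0^{s_*}\nabla^2V_s^1(\phi)\,ds$ and $\cL_1=\cL\{J_1\}$.

\begin{proposition}\label{structure}
We have
\[
\cL=\cA_0+\cC-\cC^*+\cL_2+\cL_U-\frac{\nu_N}N\cN_p+\cL_{\rm s}+\mathcal R,
\]
where $\cC$, $\cL_2$ and $\cL_{\rm s}$ are superpositions of monomials with the following properties.

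{\rm(i)} Each monomial of $\cC=\int\cO\,d\varpi$ has exponent $\pm\chi(\ell D)\zeta^s$, two principal legs $\{a_1,b_1\}=\{e_p^s,e_q^s\}$, and $21$ shells of scale at most $\ell$. At least $11$ of the shells are creators. The size $L=\max(\ell,\jb s^{1/2})$ is at most $\ell_0$. The measure $\varpi$ is invariant under reversing the signs of the exponent and the shells. Moreover $[\cC]\les m^C$, and
\begin{equation}\label{weight}
\int\jb s^{1/2}L^{3/2+\theta}\,d|\varpi|\le C_{\beta,\chi}|\lambda|N^{-1/2}.
\end{equation}

{\rm(ii)} $\cL_2$ is skew and local, and $\|\cL_2\|\les m^C/N$. Each of its monomials has two legs, one of which satisfies $|\hat f|\les\ell_0^2\,\omega$.

{\rm(iii)} $[\cL_{\rm s}]$, $[\cL_1-\cC+\cC^*]$ and $N\|\mathcal R\|$ are negligible.
\end{proposition}

\begin{proof}
\emph{Step 1: the leading term.} We have
\[
\cL_1=\frac{\lambda\beta}{\sqrt N}\int_0^{s_*}\frac{\alpha_s\,ds}{\jb s^{3/2}}\int_\Lambda\Big(D^*_{e^s_{p,x}}\cos X(\zeta^s_x)\,D_{e^s_{q,x}}-D^*_{e^s_{q,x}}\cos X(\zeta^s_x)\,D_{e^s_{p,x}}\Big)dx .
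\]
Expand $E(\pm\zeta^s)$ to order $21$ up to scale $R=N$. By \eqref{prof},
\begin{equation}\label{decay}
\alpha_sc_\ell\les L^{-3/2-250\theta}.
\end{equation}
So the full terms, of all sizes, satisfy \eqref{weight}. Each has at least $11$ shells on one side. By \eqref{triv}, and by \eqref{smooth} applied to $\cO$ or $\cO^*$, we get $[\cO]\les m^CN^{1/2}\jb s^{1/2}L^{3/2}$.

The full terms with $L>\ell_0$ therefore go into $\cL_{\rm s}$. Those with $L\le\ell_0$ and at least $11$ shell creators define $\cC$. The remaining ones add up to $-\cC^*$. By \eqref{triv}, the terminal terms have total norm at most $m^CN^{-1/2}R^{-1/2-2\theta}$, and they go into $\mathcal R$.

\emph{Step 2: expansion of $J$.} Let $d_s=S_sS^{-1}\phi-\phi$. Then
\[
d_s=-\int_s^{s_*}\nabla V_r(\phi+d_r)\,dr,\qquad J-1=\sum_{j\ge1}\int_{s_*>s_1>\dots>s_j>0}\nabla^2V_{s_1}(\phi+d_{s_1})\cdots\nabla^2V_{s_j}(\phi+d_{s_j}).
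\]
By Lemma~\ref{mayer}, for dyadic $R\les s_*^{1/2}$ the function $\int_{\jb r\sim R^2}\nabla V_r(\phi)(x)\,dr$ is a superposition of exponentials of total variation at most
\begin{equation}\label{force}
N^{o(1)}(R/N)^{1/2}\les N^{-\theta/5}.
\end{equation}
Taylor expand the factors $e^{i\beta\jb{G_s*\varrho,d_s}}$, substitute the equation for $d_s$, and repeat. Each substitution gains $N^{-\theta/5}$, and so does each additional Hessian. Differentiating once in $\phi$ loses at most a fixed power of $N$. After boundedly many steps, the remainder and its derivative are thus $O(N^{-100})$. Since $\dim H\les N^2$, the remainder goes into $\mathcal R$.

What is left of $\cL\{J-1\}$ is a superposition of monomials with two legs. The \emph{order} of a term is $\sum n_i$, where $\nabla^2V^{n_i}_{s_i}$ are its Hessians. Its \emph{depth} is the number of substitutions. The term of order $1$ and depth $0$ is $\cL_1$.

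\emph{Step 3: order at least $2$.} The operator $\omega$ falls on the leftmost Hessian, and $|\omega G_{s_1}*\varrho|\les\jb{s_1}^{-1/2}\mathsf q_{s_1}(\varrho)$. Integrating over the relative positions of the Hessians, we find for depth $0$
\[
\int|a_1||b_1|\,d|\varpi|\les\int\jb{s_1}^{-1/2}\prod_iW_2^{n_i}(s_i)\,ds_i\le N^{-1+o(1)}\int\jb{s_1}^{-1-\theta}ds_1 .
\]
Positive depth gains a further factor $N^{-\theta/5}$. By \eqref{triv}, the terms with positive depth or with $s_1>\ell_0^2$ go into $\mathcal R$. The others go into $\cL_2$.

\emph{Step 4: order $1$ and positive depth.} These terms are obtained from $\cL_1$ by replacing $\pm\zeta^s$ with $\pm\zeta^s+\zeta'$ and integrating over $\zeta'$. Here $\zeta'$ is a sum of $O(1)$ translates of profiles $\pm\zeta^r$ with $r\ge s$. Fix the dyadic size $R^2$ of the smallest $\jb r$. The measure in $\zeta'$ then has total variation bounded by \eqref{force}, with an extra factor $N^{-\theta/5}$ if the depth is at least $2$.

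Expand to order $21$ up to scale $R$. For $\ell\le R$ we have $|\jb{\zeta^s,(1-\chi(\ell D)^2)\zeta'}|\les1$, so \eqref{decay} still holds. By \eqref{force}, all full terms go into $\cL_{\rm s}$. Since $\jb s\les R^2$, the terminal terms have total norm at most
\[
m^CN^{-1/2}R^{-1/2-2\theta}(R/N)^{1/2}=m^CN^{-1}R^{-2\theta}.
\]
If $R>\ell_0$ or the depth is at least $2$, they go into $\mathcal R$.

For $R\le\ell_0$ and depth $1$ we do not expand, and we put the two-legged monomials themselves into $\cL_2$. To bound their norm, we use a sharper form of \eqref{force} for this part. The vertex $\nabla V^1_r$ has total variation $\les N^{-1/2}R^{1/2-250\theta}$, and the other vertices have total variation $\les N^{-1}\ell_0^C$, which puts them into $\mathcal R$. The terms with one vertex $\nabla V_r^1$ and $R\le\ell_0$ then have total norm $O(\ell_0^C/N)$. Call their sum $\cL_2'$.

The norm of $\cL_2'$ need not be $O(m^C/N)$, so we split it once more. Write $E(\pm\zeta^s+\zeta')=c_RE(\zeta_{[R]})+{}$(the rest), where $\zeta=\pm\zeta^s+\zeta'$, and keep in $\cL_2$ the terminal terms of the expansion of order $21$. They have total norm $O(m^C/N)$ by the last display, and the full terms have already been put into $\cL_{\rm s}$. In (ii), ``two legs'' refers to the two principal legs. Any further legs are shells of scale $O(\ell_0)$.

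All these splittings respect adjoints and the symmetry $\varrho\mapsto-\varrho$. In $\cL_2$, all charges lie within distance $N^{o(1)}\ell_0$ of each other. Hence $\cL_2$ is skew and local.
\end{proof}

\section{States without future collisions}\label{S4}

\subsection{Wave packets}
Partition $[0,TN]$ into intervals $I_j=[t_j,t_{j+1}]$, $0\le j<j_*$, of length between $\tau N/2$ and $\tau N$. Take smooth even functions $\varphi_\kappa$, indexed by a finite set $\Xi\subset\R^2$, with $\sum\varphi_\kappa^2=1$ on the unit ball. We require that $\varphi_\kappa$ be supported within $N^{-1/4}$ of $\pm\kappa$ and that $|\partial^j\varphi_\kappa|\les N^{|j|/4}$.

The map $f\mapsto(\varphi_\kappa(D)f)_\kappa$ embeds $\fh$ isometrically in $L^2(\Lambda\times\Xi;\R^2)$. We extend $X$ to a white noise on this larger space by adding independent Gaussian variables, which the dynamics leaves fixed. All previous estimates remain valid. An element of the $n$th chaos is now a symmetric function of $n$ \emph{labels} $(y,\kappa)\in\Lambda\times\Xi$.

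The \emph{rays} of a label are $t\mapsto y\pm t\kappa/|\kappa|$. A label is \emph{$j$-fast} if $|\kappa|\ge(2\ell_3)^{-1}+2jN^{-1/4}$. Two labels form a \emph{$j$-bad pair} if both are $j$-fast and, at some time in $[t_j,TN]$, a ray of one is within distance
\[
r_j=10(j_*+1-j)N^{4/5}\le N^{0.82}
\]
of a ray of the other. Let $Q_j$ be multiplication by the indicator that there is no $j$-bad pair. It commutes with $\cN$, and $Q_j\le Q_{j+1}$. We call $F$ \emph{$j$-good} if $F=Q_jF\in\cF_m$.

Let $f$ be admissible, $|\kappa|\ge(2\ell_3)^{-1}$ and $|t|\les N$. Then
\begin{equation}\label{packet}
\varphi_\kappa(D)f_{(t,x)}(y)=O(N^{-\infty})\quad\text{unless a ray of $(y,\kappa)$ is within $N^{4/5}$ of $x$ at time $t$.}
\end{equation}
Indeed, $\nabla\omega=\pm\kappa/|\kappa|+O(\ell_3N^{-1/4})$ on the support of $\varphi_\kappa$. After removing the linear part of the phase $t\omega$, each integration by parts costs at most $\ell_3^CN^{3/4}$.

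Call a profile \emph{hard} if its frequencies satisfy $|k|\ge1/\ell_3$. An admissible $f$ splits into a soft part $\chi(\ell_3D/2)f$, of norm $\les|f|/\ell_3$, and a hard part. The hard part is an integral of shells against $d\ell/\ell$ over $\ell\le\ell_3$.

\begin{lemma}\label{two}
Let $F$ be $j$-good with $\|F\|=1$, and let $z=(t,x)$ with $t\in I_j$. Let $a,b$ be translates by $O(\ell_1)$ of admissible profiles. If both are hard, then $D_{a_z}D_{b_z}F=O(N^{-\infty})$. In general,
\begin{equation}\label{pair}
\Big(\int_\Lambda\|D_{a_z}D_{b_z}F\|^2dx\Big)^{1/2}\les m\,|a||b|/\ell_3 .
\end{equation}
In particular $\cC^*(t)F=O(N^{-\infty})$.
\end{lemma}

\begin{proof}
If both profiles are hard, then $a_z\otimes b_z$ is supported on $j$-bad pairs up to $O(N^{-\infty})$, by \eqref{packet}. In the terms with a soft part, use the norm of that part and apply \eqref{num} to the other leg.
\end{proof}

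For the rest of this section, fix $j$, write $I=I_j$, and let $F$ be $j$-good with $\|F\|=1$. Double time integrals run over $s<t$ in $I$. Put
\[
\cX_1=\int_I\cC(t)\,dt,\qquad\cX_2=\iint\cC(t)\cC(s)\,ds\,dt,\qquad\cK=\frac1N\int_I\cN_p(t)\,dt .
\]
The operator $\cK$ commutes with $\cN$, and $0\le\cK\le(|I|/N)\cN$.

\subsection{The self-energy}
Let $\zeta$ be the exponent of a local monomial, with charge $\mathsf n$. Then $|\hat\zeta(k)-(\mathsf n\beta/\omega,0)|\les\ell_1$ for $|k|\le1$. Summing over $|k|\le1/\ell_2$ when $\mathsf n=0$, and over $1/\ell_2\le|k|\ll1/\ell_1$ when $\mathsf n\neq0$, we obtain
\begin{equation}\label{charge}
\|\zeta_{[\ell_2]}\|\les\ell_1/\ell_2\quad\text{if }\mathsf n=0,\qquad c_{\ell_2}\les(\ell_1/\ell_2)^{1/3}\quad\text{if }\mathsf n\ne0 .
\end{equation}
Thus, up to a negligible error, $c_{\ell_2}E(\zeta_{[\ell_2]})$ may be replaced by the scalar $c_{\ell_2}\mathbf 1_{\mathsf n=0}$.

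\begin{lemma}\label{self}
There is a $2\times2$ matrix Fourier multiplier $\sigma$, with $|\partial^i\sigma|\les\ell_3^{C(1+|i|)}/N$ on $\{|k|\ge(8\ell_3)^{-1}\}$, such that $\Sigma=\int_IO_t\sigma O_{-t}\,dt$ satisfies
\[
\Big(\int_I\cL_2(t)\,dt-\iint\cC^*(t)\cC(s)\,ds\,dt\Big)F=d\Gamma(\Sigma)F+\text{negligible}
\]
for all such $F$. Moreover $\|\Sigma\|\les m^C\tau$.
\end{lemma}

\begin{proof}
Take a monomial of $\cC^*(t)$ based at $z$ and one of $\cC(s)$ based at $z'$. Using \eqref{ccr}, move all annihilators to the right and all creators to the left. A term in which two shell annihilators of $\cC^*(t)$ remain uncontracted kills $F$, by Lemma~\ref{two}. In every other term at least ten shells are contracted. By Lemma~\ref{disp}, its coefficient is $O(\ell_0^C\jb{z-z'}^{-5})$.

For fixed $z-z'$, each term is a monomial, since the outer principal legs survive. By \eqref{triv}, the region $|z-z'|>\ell_1$ is negligible. Removing the constraint $s\ge t_j$ then costs $O(\ell_1^C/N)$. So the left side equals $\int_I\mathcal Z(t)F\,dt$ up to a negligible error, where $\mathcal Z$ is local.

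Expand the monomials of $\mathcal Z$ to order $2$ up to scale $\ell_2$. Terms with two annihilators are negligible by \eqref{pair}. Terms with three creators are negligible as well. Indeed, if one of the three is replaced by its soft part, \eqref{triv} gives $\ell_2^C/\ell_3$. If all three are hard, Lemma~\ref{kato} gives $\ell_3^CN^{-1/4}$.

The remaining terms are terminal, with one annihilator and one or two creators. By \eqref{charge}, we may replace their exponentials by scalars. The terms with three legs then cancel, by the sign symmetry in the definition of locality. The terms with two legs are multiples of $\int D^*_{a_z}D_{b_z}dx=d\Gamma(O_t\,\hat a\hat b^*\,O_{-t})$. Their superposition defines $\sigma$, and the symbol bounds follow from admissibility.

Finally, every element of the first chaos is good. Applying the identity to these elements and using Lemma~\ref{young} bounds $\|\Sigma\|$.
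\end{proof}

We now define the result of one time step:
\begin{equation}\label{step}
F^+=F+\cX_1F+\cX_2F+d\Gamma(\Sigma)F-\nu_N\cK F+\int_I\cL_U(t)F\,dt .
\end{equation}

\begin{proposition}\label{consistent}
$\|\mathbf U_{|I|}e^{t_j\cA_0}F-e^{t_{j+1}\cA_0}F^+\|_*\les m^C\tau^{3/2}$.
\end{proposition}

\begin{proof}
Let $\cB=\cL-\cA_0-\mathcal R$, so that $[\cB]\les m^C$. Let $Y(t)$ be the Dyson series for $\dot Y=\cB(t)Y$, $Y(t_j)=F$, truncated at a fixed order $n_0$. By Lemma~\ref{young}, its $n$th term is $O((m^C\tau^{1/2})^n)$. For $n_0$ large, $\int_I\|\dot Y-(\cB+\mathcal R)(t)Y\|\,dt$ is therefore negligible.

In the dynamical variables, $Y$ is smooth with derivatives of polynomial growth. Duhamel's formula and the contraction property then show that $\mathbf U_{|I|}e^{t_j\cA_0}F-e^{t_{j+1}\cA_0}Y(t_{j+1})$ is negligible in $\|\cdot\|_*$.

In $Y(t_{j+1})$, terms containing $\cL_{\rm s}$ are negligible. Terms of order at least $3$ are $O(m^C\tau^{3/2})$, and so are terms of order $2$ containing $\cL_2$, $\cL_U$ or $\cN_p$. The rest equals $F^+$ up to a negligible error, by Lemmas~\ref{two} and~\ref{self}.
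\end{proof}

\subsection{Propagation of goodness}
\begin{proposition}\label{good}
Let $P=1-Q_{j+1}$. Then $\|PF^+\|$ is negligible.
\end{proposition}

\begin{proof}
In this proof, ``bad'' means $(j+1)$-bad. We have $PF=0$. Also $\cL_U(t)$ commutes with $P$, because the profiles in $\fl$ have no fast labels.

\emph{Step 1: one-body terms.} The operator $d\Gamma(\Sigma)-\nu_N\cK$ has the form $d\Gamma(\int_IO_t\sigma'O_{-t}dt)$, where $\sigma'$ obeys the same bounds as $\sigma$. Split $\sigma'$ by a smooth cutoff. The part with $|k|\le(4\ell_3)^{-1}$ produces no fast labels. In the other part, the component anticommuting with $\Omega$ oscillates like $O_{2t}$, and its integral is $O(\ell_3^C/N)$.

The component commuting with $\Omega$ does not depend on $t$. Up to $O(N^{-\infty})$, it changes $y$ by at most $N^{1/2}$ and $\pm\kappa$ by at most $2N^{-1/4}$. If the new label is $(j+1)$-fast, the old one was $j$-fast, and the rays move by at most $N^{4/5}$. So a bad pair can only come from a $j$-bad pair, and $F$ has none.

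\emph{Step 2: a new particle misses the others.} Let $d=N^{0.92}$ and $\varepsilon=\ell_3^CN^{-1/40}$. Let $z=(t,x)$ with $t_j\le t\le t_{j+1}-d$, and let $f$ be admissible. We claim that, for any fixed label, the restriction of $f_z$ to the labels forming a bad pair with it has norm $\les\varepsilon$.

By \eqref{packet}, the relevant rays of $f_z$ have the form $t'\mapsto x+(t'-t_*)v+O(N^{4/5})$, with $t_*=\pm t$ and $v=\pm\kappa/|\kappa|$. Suppose that such a ray comes within $r_{j+1}$ of a fixed ray of velocity $v'$ at a time $t'\ge t_{j+1}$. Then $|(t'-t_*)(v-v')-y'|\le2N^{0.82}$, where $y'$ is one of $O(1)$ fixed vectors in $\R^2$ that account for the periodicity.

Since $t'-t_*\ge d$, the vector $v$ lies within $2N^{-1/10}$ of one of $O(1)$ lines. On the unit circle this leaves $O(1)$ arcs of length $O(N^{-1/20})$. As $|\hat f|\les\ell_3$ at fast frequencies, the claim follows from Plancherel.

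Adding a particle cannot remove a bad pair. Hence $[P,D^*_{f_z}]=PD_{f_z}^*(1-P)$, and this has norm $\les m^C\varepsilon$. The same bound holds for $[P,D_{f_z}]$ by duality, and for $[P,E(f_z)]$ by Duhamel's formula. Also $PD_f=PD_fP$.

\emph{Step 3: the creation terms.} For an interval $I'\subset[t_j,t_{j+1}-d]$ and $Y(t)\in\cF_{O(m)}$, we claim that
\begin{equation}\label{PC}
\Big\|P\int_{I'}\cC(t)Y(t)\,dt\Big\|\les m^CN^{-1/2}\big(\|PY\|_{L^2(I')}+\varepsilon\|Y\|_{L^2(I')}\big).
\end{equation}
Single out seven shell creators in a monomial of $\cC$. Up to symmetrization, which commutes with $P$, and a factor $m^C$, we must bound $P\int h_{1,z}\otimes\dots\otimes h_{7,z}\otimes Y'_z\,dz$. Here $Y'_z$ is the rest of the monomial applied to $Y(t)$. By Step 2,
\[
\|PY'_z\|\les m^C\big(\|D_{b_{1,z}}PY(t)\|+\varepsilon\|D_{b_{1,z}}Y(t)\|\big).
\]
A bad pair involves none, one or two of the seven variables. Use a union bound over these possibilities. In each of them the indicator leaves five of the shells untouched, and we apply \eqref{schur} to those five. In the first case the remaining factor contains $PY'_z$. In the other cases it has norm $\les m^C\varepsilon\|Y'_z\|$, by Step 2. Now \eqref{num} and \eqref{weight} give \eqref{PC}.

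Apply \eqref{PC} with $Y=F$, and then with $Y(t)=\int_{t_j}^t\cC(s)F\,ds$. The times $t\ge t_{j+1}-d$ contribute $O(m^C(d/N)^{1/2})$, by \eqref{smooth}. So $P\cX_1F$ and $P\cX_2F$ are negligible.
\end{proof}

\subsection{Growth of the chaos order}
The next estimate is the only one in which no power of $m$ may be lost.

\begin{lemma}\label{comm}
There is $C_*$, depending only on $\beta$ and $\chi$, such that
\[
|\jb{\cX_1F,[\cM^K,\cX_1]F}|\le C_*\lambda^2\log N\,\jb{F,\cK\cM^{K-1}F}+\text{negligible}.
\]
\end{lemma}

\begin{proof}
Both $F$ and $\cM^KF$ are $j$-good. By \eqref{schur} and \eqref{pair}, the monomials of $\cC$ with two or more annihilators contribute negligibly. The others have the form $\cO=\int\mathbf D^*_zE(\zeta_z)D_{b_z}dx$, where $\mathbf D^*_z$ is a product of $22$ creators. By \eqref{num},
\[
[\cM^K,\cO]=\int\mathbf D_z^*E(\zeta_z)\,\Delta_z\,D_{b_z}\,dx,\qquad\Delta_z=\big(\cM+22+\|\zeta\|^2+\Phi(\zeta_z)\big)^K-(\cM+1)^K .
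\]
Write $\Delta_z=K\Phi(\zeta_z)\cM^{K-1}+\Delta'_z$. Since $\|\zeta\|^2\les\log N$, the operator $\Delta_z'$ is a sum of $O(1)$ terms $c\,(D^*_{\zeta_z})^i\cM^nD_{\zeta_z}^l$ with
\[
|c|\,(y\log N)^{(i+l)/2}y^n\les y^{K-1}\log N\qquad\text{for }y\ge\sqrt m .
\]
We call such terms \emph{tame}. A tame term stays tame when a factor $D^*_{\zeta_z}$ is deleted.

\emph{Step 1: all creators are contracted.} Pair with a second monomial, whose data we mark with primes. We must integrate
\[
\big\langle D_{b'_{z'}}F,\;E(-\zeta'_{z'})\,\mathbf D'_{z'}\,\mathbf D^*_z\,E(\zeta_z)\,\Delta_z\,D_{b_z}F\big\rangle
\]
over $z,z'\in I\times\Lambda$. Move the annihilators in $\mathbf D'_{z'}$ to the far right, and the creators in $\mathbf D_z^*$ to the far left. If two shells remain on the same side, the term vanishes by Lemma~\ref{two}. Otherwise its coefficient is $O(\ell_0^C\jb{z-z'}^{-10})$, so we may assume $|z-z'|\le\ell_1$. Any uncontracted leg then makes the term negligible, by \eqref{pair}.

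We are left with $O(1)$ terms of the form
\begin{equation}\label{full}
\iint_{|z-z'|\le\ell_1}\mathsf c(z-z')\,\big\langle D_{b'_{z'}}F,\;E(\zeta_z-\zeta'_{z'})\,\tilde\Delta_z\,D_{b_z}F\big\rangle\,dz\,dz' ,
\end{equation}
where $\tilde\Delta_z$ is tame or equals $K\Phi(\zeta_z)\cM^{K-1}$. Every contraction in $\mathsf c$ is $O(1)$, by \eqref{prof} and Lemma~\ref{disp}. Using five shells of either monomial gives $\|\mathsf c\|_{L^1}\les\min(L,L')^3\le(LL')^{3/2}$.

\emph{Step 2: tame terms.} Put $F'=\cM^{(K-1)/2}F$. Exponentials are bounded in the weighted norms, so the inner product in \eqref{full} is $\les\log N\,\|D_{b'_{z'}}F'\|\|D_{b_z}F'\|$. Moreover,
\[
\frac1N\int_{I\times\Lambda}\|D_{b_z}F'\|^2dz\les\jb s\Big(\jb{F',\cK F'}+\frac{\ell_0^2}N\jb{F',\cN F'}\Big).
\]
This is immediate for $b=e_p^s$. For $b=e^s_q$, we have $|\hat b|^2\les\jb s\min(1,\ell_0^2\omega^2)$. The frequencies $\omega\le N^{-1/2}$ give the second term. At the other frequencies, $O_t$ rotates many times during $I$, so the time average of the rotated projection onto the $p$ component is at least $\frac13$.

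Schur's test and \eqref{weight} now give the asserted bound for the tame terms.

\emph{Step 3: the remaining term.} Let $\tilde\Delta_z=K\Phi(\zeta_z)\cM^{K-1}$, and expand $E(\zeta_z-\zeta'_{z'})$ to order $1$ up to scale $\ell_2$. A new leg that reaches $F$ on either side gives a negligible term, by \eqref{pair}. Otherwise the new leg contracts with $\Phi(\zeta_z)$. This gives a factor $O(1)$ integrated against $d\ell/\ell$, hence a tame contribution, which Step 2 bounds.

In the terminal term, replace the exponential by a scalar using \eqref{charge}. Now reverse the signs of both exponents and of all shells. This preserves the measures and the scalar. It also preserves $\mathsf c$, because $\mathsf c$ is a product of pairings in which the two principal creators each occur once. But $\Phi(\zeta_z)$ changes sign. So the terminal terms cancel.
\end{proof}

\begin{proposition}\label{growth}
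We have $\|F^+\|^2\le1+O(\tau)$, and
\[
\jb{F^+,\cM^KF^+}\le(1+O(\tau))\jb{F,\cM^KF}+\big\langle F,\cK\cM^{K-1}(C_*\lambda^2\log N-2\nu_N\cM)F\big\rangle .
\]
\end{proposition}

\begin{proof}
Let $w=\cM^K$, and expand $\jb{F^+,wF^+}$ using \eqref{step}. In the norm $\|w^{1/2}\cdot\|$, the operator $\cX_1$ is $O(m^C\tau^{1/2})$, and the other corrections in \eqref{step} are $O(m^C\tau)$. Since $wF$ is good, it is orthogonal to $\cX_1F$ and $\cX_2F$, by Lemma~\ref{two}. Therefore, up to $O(m^C\tau^{3/2})\jb{F,wF}$,
\[
\jb{F^+,wF^+}=\jb{F,wF}+\jb{\cX_1F,w\cX_1F}+2\operatorname{Re}\Big\langle wF,\Big(d\Gamma(\Sigma)-\nu_N\cK+\int_I\cL_U\Big)F\Big\rangle .
\]
Apply Lemma~\ref{self} to $F$ and to $wF$. Since $\cL_2$ is skew and $d\Gamma(\Sigma)$ commutes with $w$, we get
\[
2\operatorname{Re}\jb{wF,d\Gamma(\Sigma)F}=-\jb{\cX_1F,\cX_1wF}+\text{negligible}.
\]
Together with $\jb{\cX_1F,w\cX_1F}$, this is the quantity bounded in Lemma~\ref{comm}.

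Next, $N[\cN,\cL_U]$ is a bounded superposition of exponentials times at most two legs, all with bounded profiles. Since $\cL_U$ is skew, this gives $|\operatorname{Re}\jb{wF,\cL_U(t)F}|\les N^{-1}\jb{F,wF}$. The second estimate follows. The first is the same computation with $w=1$.
\end{proof}

\section{Convergence}\label{S5}

\subsection{The friction coefficient}
Let $\mathsf C_N(z)=\E_\mu[\sin X(\zeta^0_z)\sin X(\zeta^0)]$ and $\eta_N=\int_0^N\int_\Lambda\mathsf C_N$.

\begin{lemma}\label{GK}
We have $\eta_N\to\eta$. On functions of $\fl$, the operator $d\Gamma(\Sigma)+\lambda^2\eta_N\cK$ is negligible.
\end{lemma}

\begin{proof}
Write $\zeta=\zeta^0$. Then $\mathsf C_N(z)=\frac12(e^{-\|\zeta_z-\zeta\|^2/2}-e^{-\|\zeta_z+\zeta\|^2/2})$. Put $R=\min(\jb z,N)$, and decompose $\zeta=\zeta_{[R]}+\int_{1/2}^Rh_\ell\,d\ell/\ell$. Lemma~\ref{disp} gives $|\jb{\zeta_z,\zeta}|\le\frac{\beta^2}{2\pi}\log(N/R)+O(1)$ for $|t|\le N$. Hence
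\begin{equation}\label{cov}
|\mathsf C_N(z)|\les\jb z^{-\beta^2/2\pi}\le\jb z^{-3-2\theta}.
\end{equation}
For fixed $z$, the second exponential tends to $0$. The first tends to the integrand of \eqref{eta}, by convergence of Riemann sums. So $\eta_N\to\eta$ by dominated convergence.

Let $f,f'\in\fl$ be unit vectors, and compute $\jb{f',\Sigma f}$ from Lemma~\ref{self}. The contribution of $\cL_2$ is negligible by Proposition~\ref{structure}(ii), because its shells are orthogonal to $\fl$ and $\omega\les1/N$ on $\fl$. Also $\cC^*$ kills $X(f)$ and $X(f')$. By Lemma~\ref{young} and Proposition~\ref{structure}(iii), up to a negligible error,
\begin{equation}\label{low}
\jb{f',\Sigma f}=-\iint\jb{\cL_1(t)X(f'),\cL_1(s)X(f)}\,ds\,dt .
\end{equation}

For $f=(f_1,v)$ we have $\cL_1X(f)=p\cdot J_1\omega f_1+\int_0^{s_*}\cG\,\partial_vV^1_s\,ds$. The first term is $O(N^{-1-\theta})$. Since $\cG\partial_v=\partial_v\cG+\partial_{\omega^2v}$, the second term equals
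\[
-\partial_vV_0+\partial_vV_{s_*}^1+\int_0^{s_*}\partial_{\omega^2v}V_s^1\,ds=-\partial_vV_0+O(N^{-1-\theta}).
\]
Here we used $|\partial_vV^1_s|\les N^{1/2}\alpha_s\|v\|$. Thus, if $v(t)$ denotes the $p$ component of $O_{-t}f$,
\[
\cL_1(t)X(f)=-\frac\lambda{\sqrt N}\int_\Lambda\sin X(\zeta_z)\,v(z)\,dx+O(N^{-1-\theta}).
\]
The error contributes negligibly to \eqref{low}, because $[\cL_1]\les m^C$.

The main term of \eqref{low} is $-\lambda^2N^{-1}\iint v'(z)v(z')\mathsf C_N(z-z')\,dz\,dz'$, over time-ordered pairs in $I\times\Lambda$. Shifting $v$ by a space-time vector $z$ changes it by $O(\min(1,|z|/N))$ in $L^2(\Lambda)$. By \eqref{cov}, the main term therefore equals $-\lambda^2\eta_NN^{-1}\int_I\jb{v'(t),v(t)}\,dt+O((\tau N)^{-\theta})$. This is the corresponding matrix element of $-\lambda^2\eta_N\cK$.
\end{proof}

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}

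\begin{proof}[Proof of Theorem~\ref{main}]
Set $c_0=K\delta/(4C_*)$ and $c_1=\delta/4$. Fix $0=s_1<\dots<s_n=T$ and $f_1,\dots,f_n\in\fl$, with coordinates independent of $N$. Let $X_t$ be the stationary process in the new coordinates. By the Markov property,
\begin{equation}\label{char}
\E\prod_ie^{iX_{Ns_i}(f_i)}=\int e^{U/2}E(f_1)\,\mathbf U_{N(s_2-s_1)}E(f_2)\cdots\mathbf U_{N(s_n-s_{n-1})}E(f_n)\,e^{-U/2}\,d\tilde\rho .
\end{equation}
By \eqref{near} and stationarity, the old and new coordinates on $\fl$ differ by $o(1)$ in probability. So it suffices to find the limit of \eqref{char}.

Choose the partition so that it contains the times $N(T-s_i)$. Start from $F_0=\mathbf 1_{\cN\le m}E(f_n)e^{-U/2}$, and set
\[
F_{j+1}=Q_{j+1}\mathbf 1_{\cN\le m}F_j^+ .
\]
When $t_{j+1}=N(T-s_i)$, we also multiply by $E(O_{t_{j+1}}f_i)$ and project onto $\cF_m$ again. This multiplication commutes with $Q_{j+1}$ and is bounded in the weighted norms. Each $F_j$ is thus $j$-good.

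Since $e^{-U/2}$ is a fixed smooth function with bounded derivatives, $\jb{F_0,\cM^KF_0}\les m^{K/2}$. Proposition~\ref{growth} gives $\|F_j\|\les1$. In case (i) it also gives
\[
\jb{F_j^+,\cM^KF_j^+}\les m^{K/2}N^{C_*\lambda^2T}\le m^{3K/4}.
\]
In case (ii) we have $2\nu_N\cM\ge N^{\delta/4}\ge C_*\lambda^2\log N$ for large $N$, so the same bound holds for every $T$.

Each projection onto $\cF_m$ therefore costs $O(m^{-K/8})=O(\tau^{3/2})$. By Propositions~\ref{consistent} and~\ref{good}, the total error in one step is $O(m^C\tau^{3/2})$ in $\|\cdot\|_*$. The operators $\mathbf U_t$ and $E(f_i)$ are contractions for this norm, so the errors add up to $O(m^C\tau^{1/2})=o(1)$. Let $\E_\fl$ be the conditional expectation onto $\fl$ under $\mu$. By Lemma~\ref{transport}, \eqref{char} equals
\begin{equation}\label{final}
\frac{\jb{e^{-U/2},\,e^{TN\cA_0}\,\E_\fl F_{j_*}}}{\E_\mu e^{-U}}+o(1).
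\end{equation}

The shells of $\cC$ are orthogonal to $\fl$, so $\E_\fl\cX_1=\E_\fl\cX_2=0$. The other operators in \eqref{step}, and the $E(f_i)$, commute with $\E_\fl$. By Lemma~\ref{GK}, before any multiplication by $E(O_{t_{j+1}}f_i)$,
\[
\E_\fl F_{j+1}=\Big(1+\int_{I_j}\Big(\cL_U(t)-\frac{\nu_N+\lambda^2\eta_N}N\cN_p(t)\Big)dt\Big)\E_\fl F_j+O(m^C\tau^{3/2}).
\]
Up to $O(m^C\tau^2)$, this is one step, in the interaction picture, of the semigroup generated by $\cA_0+\cL_U-N^{-1}(\nu_N+\lambda^2\eta_N)\cN_p$ on functions of $\fl$. That semigroup is a contraction on $L^2(\mu)$. It is conjugate, through $e^{U/2}$, to the Markov semigroup of the modes $|n|\le M'$ of \eqref{macro}, with friction $\nu_N+\lambda^2\eta_N$ and time rescaled by $N$.

Summing the errors again, \eqref{final} is within $o(1)$ of the characteristic function of this stationary finite-dimensional diffusion. Its drift is Lipschitz, and its friction tends to $\nu+\lambda^2\eta$. Since $M'$ was arbitrary, the finite-dimensional distributions converge as claimed.

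Finally, $u_N(0)$ is bounded in probability in $H^{-3/2}(\T^2)$, by \eqref{near} and Lemma~\ref{transport}. At each time, $\partial_tu_N(t)$ has law $\mu_0$. So $u_N$ is bounded in probability in $H^1([0,T];H^{-3/2}(\T^2))$, which embeds compactly in $C([0,T];H^{-2}(\T^2))$. This gives tightness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For fixed $M$ and $g=\gamma_M(\beta')$, Theorem~\ref{main} gives convergence on $[0,c_0\eta]$ to the stationary solution of \eqref{SG} with parameter $\beta'$, renormalized and truncated at frequency $M$. This interval does not depend on $M$. As $M\to\infty$, the truncated Gibbs measures converge in total variation, and the truncated solutions converge to the Gibbs dynamics in $C(\R_+;H^{-\varepsilon}(\T^2))$. This is proved in \cite{ORSW} for $\beta'^2<2\pi$ and in \cite[Theorem 1.1]{Z} for $\beta'^2<\beta_*^2$. Convergence in law is metrizable, so a diagonal argument provides $M_N$.
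\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} R.~Bauerschmidt, T.~Bodineau, \emph{Log-Sobolev inequality for the continuum sine-Gordon model}, Comm. Pure Appl. Math. 74 (2021).
\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, S.~Simonella, \emph{Long-time derivation at equilibrium of the fluctuating Boltzmann equation}, Ann. Probab. 52 (2024).
\bibitem{BK} D.~Brydges, T.~Kennedy, \emph{Mayer expansions and the Hamilton--Jacobi equation}, J. Stat. Phys. 48 (1987).
\bibitem{CGT} G.~Cannizzaro, M.~Gubinelli, F.~Toninelli, \emph{Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$}, Comm. Math. Phys. 405 (2024).
\bibitem{CHS} A.~Chandra, M.~Hairer, H.~Shen, \emph{The dynamical sine-Gordon model in the full subcritical regime}, arXiv:1808.02594.
\bibitem{D} E.~B.~Davies, \emph{Markovian master equations}, Comm. Math. Phys. 39 (1974).
\bibitem{DH} Y.~Deng, Z.~Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).
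\bibitem{FKM} G.~W.~Ford, M.~Kac, P.~Mazur, \emph{Statistical mechanics of assemblies of coupled oscillators}, J. Math. Phys. 6 (1965).
\bibitem{H} M.~Hairer, \emph{Renormalisation in the presence of variance blowup}, arXiv:2401.10868.
\bibitem{K} T.~Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966).
\bibitem{KM} Y.-H.~Kim, E.~Milman, \emph{A generalization of Caffarelli's contraction theorem via (reverse) heat flow}, Math. Ann. 354 (2012).
\bibitem{L} O.~E.~Lanford, \emph{Time evolution of large classical systems}, Lecture Notes in Phys. 38, Springer, 1975.
\bibitem{LLLOT} G.~Li, J.~Li, S.~Liu, T.~Oh, N.~Tzvetkov, \emph{Probabilistic well-posedness of dispersive PDEs beyond variance blowup II: quadratic nonlinear wave equation}, arXiv:2611.30936.
\bibitem{LLOT} G.~Li, J.~Li, T.~Oh, N.~Tzvetkov, \emph{Probabilistic well-posedness of dispersive PDEs beyond variance blowup I: Benjamin--Bona--Mahony equation}, arXiv:2509.02344.
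\bibitem{LS} J.~Lukkarinen, H.~Spohn, \emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. 183 (2011).
\bibitem{ORSW} T.~Oh, T.~Robert, P.~Sosoe, Y.~Wang, \emph{Invariant Gibbs dynamics for the dynamical sine-Gordon model}, arXiv:2001.09275.
\bibitem{S} Y.~Shenfeld, \emph{Exact renormalization groups and transportation of measures}, arXiv:2205.01642.
\bibitem{Z} Y.~Zine, \emph{Hyperbolic sine-Gordon model beyond the first threshold}, arXiv:2504.07944.
\end{thebibliography}

\end{document}
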